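# Fermi Liquid Behavior of Interacting Fermi Gases in Three Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study fermions with a weak short-range interaction in the thermodynamic limit, on a lattice or in the continuum with an ultraviolet cut-off. In every dimension, and for every symmetric Fermi surface with non-vanishing Fermi velocity, we prove that the pressure and the two-point function are analytic in the coupling constant $\lambda$ at all temperatures above $e^{-c/|\lambda|}$.

For strictly convex Fermi surfaces in dimension $d\ge3$ we prove that the system is a Fermi liquid throughout this range. The self-energy has two bounded derivatives, the quasi-particle weight is $1+O(\lambda^2)$, and the momentum distribution is within $O(\lambda^2)$ of a Fermi–Dirac distribution.

The proof uses no sector decomposition. It rests on an extension to trees of the estimate for cubic fermionic operators in [12, 13].

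## 1 Introduction

We consider Hamiltonians $H=H_0+\lambda V$, where $H_0$ is the kinetic energy of fermions at positive density and $V$ is a two-body interaction. For $\lambda=0$ the low-temperature physics is determined by the Fermi surface. Landau's theory [1] asserts that in three dimensions this remains true for $\lambda\neq0$, with a deformed surface and with quasi-particles in place of particles.

This cannot be expected down to zero temperature. An attractive interaction should cause superconductivity at a temperature of order $e^{-c/|\lambda|}$, and Kohn and Luttinger [2] argued that a repulsive one eventually does too. Salmhofer [3] therefore defined Fermi liquid behavior by convergence in the region $|\lambda|\log\beta\le c$, together with regularity of the self-energy uniformly in the inverse temperature $\beta$. Order by order in perturbation theory the problem is well understood [3, 4].

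In two dimensions convergence was proved by Disertori and Rivasseau [6] for a circular Fermi surface, and by Benfatto, Giuliani and Mastropietro [7] for the Hubbard model at low density. Feldman, Knörrer and Trubowitz [8] treated asymmetric Fermi surfaces at zero temperature. These works rely on the sector counting introduced in [5], which fails for $d\geq3$.

In three dimensions Magnen and Rivasseau [9] controlled a single scale, and Disertori, Magnen and Rivasseau [10] controlled the contributions that need no renormalization; see also [11]. As far as we know, the full three-dimensional problem has remained open.

Three-dimensional Fermi gases have meanwhile been studied by operator methods. Bosonization gives the correlation energy in the mean-field regime [12–15] and an upper bound on it in the thermodynamic limit [16]. It also gives the momentum distribution of trial states; see [17] and the references there. These methods do not reach exponentially small energy scales. We show that one of their ingredients, the anticommutator estimate of Christiansen's thesis [12, Section 5.1], can be developed into a replacement for sector counting.

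### 1.1 Main Results

For fermions with $s$ spin states on $(\mathbb Z/L\mathbb Z)^d$ let
$$
H_L=\sum_{\mathbf k,\sigma}e(\mathbf k)\hat c^*_{\mathbf k,\sigma}\hat c_{\mathbf k,\sigma}+\lambda\sum_{\mathbf x,\sigma,\tau}\ \sum_{\mathbf y\in(\mathbb Z^d)^3}v(\mathbf y)\,c^*_{\mathbf x,\sigma}c^*_{\mathbf x+\mathbf y_1,\tau}c_{\mathbf x+\mathbf y_2,\tau}c_{\mathbf x+\mathbf y_3,\sigma}.
$$
The dispersion relation $e$ is a smooth, real, even function on $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$ and includes the chemical potential. The kernel $v$ is real, even, decays faster than any power, and makes $H_L$ self-adjoint for real $\lambda$. We assume throughout that
$$
\nabla e\neq0\quad\text{on the Fermi surface } S=\{e=0\}.\tag{1.1}
$$
Let $\Xi_L=\operatorname{tr}e^{-\beta H_L}$, and for $k_0\in\frac\pi\beta(2\mathbb Z+1)$ let
$$
G_L(k_0,\mathbf x)=\Xi_L^{-1}\int_0^\beta e^{-ik_0t}\operatorname{tr}\big(e^{-(\beta-t)H_L}c_{\mathbf x,\sigma}e^{-tH_L}c^*_{0,\sigma}\big)\,dt .
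$$
The constants $c,C>0$ below depend only on $d,s,e,v$.

**Theorem 1.1.** *Let $d\ge1$, $\beta\ge2$ and $I_\beta=[-c/\log\beta,\,c/\log\beta]$. There is a complex neighborhood of $I_\beta$ on which $\Xi_L\neq0$ for all $L\ge8\beta$. On it, $(\beta L^d)^{-1}\log\Xi_L$ and $G_L(k_0,\mathbf x)$ converge as $L\to\infty$ to analytic functions of $\lambda$.*

*For $\lambda\in I_\beta$ the limit of $G_L$ has the spatial Fourier transform*
$$
\hat G(k)=\frac1{ik_0+e(\mathbf k)+\Sigma(k)},\qquad k=(k_0,\mathbf k).
$$
*Here $\Sigma\in C^2(\mathbb R\times\mathbb T^d)$ is even in $\mathbf k$ and satisfies*
$$
\overline{\Sigma(k)}=\Sigma(-k),\qquad\|\Sigma\|_\infty\le C|\lambda|,\qquad\|\nabla\Sigma\|_\infty\le C|\lambda|\log\beta\le\tfrac12 .
$$

The theorem needs no curvature, no condition on nesting and no counterterm. The range $I_\beta$ is the largest one can expect in this generality, up to the value of $c$.

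These bounds do not yet distinguish a Fermi liquid from a one-dimensional Luttinger liquid. Our second result does.

**Theorem 1.2.** *Suppose in addition that $d\ge3$ and that $S$ is the boundary of a convex body in $(-\pi,\pi)^d$ with positive Gauss curvature. Then for $\lambda\in I_\beta$ the function $\Sigma$ can be chosen of the form $\lambda\Sigma_{\rm I}(\mathbf k)+\lambda^2\Sigma_{\rm II}(k)$, where $\Sigma_{\rm I},\Sigma_{\rm II}$ depend on $\lambda,\beta$ and obey*
$$
\|\Sigma_{\rm I}\|_{C^2}+\|\Sigma_{\rm II}\|_{C^1}\le C,
$$
$$
|\nabla\Sigma_{\rm II}(k)-\nabla\Sigma_{\rm II}(k')|\le C|k-k'|\log^2\min\{\beta,\,2+|k-k'|^{-1}\}.
$$
*In particular $\|\Sigma\|_{C^2}\le C(|\lambda|+\lambda^2\log^2\beta)$, which is bounded uniformly in $\beta$.*

The choice concerns only the interpolation between Matsubara frequencies. The last estimate is the second-derivative condition of Salmhofer's criterion, here for the full self-energy. We do not address the higher tangential derivatives also considered in [3].

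**Corollary 1.3.** *In the setting of Theorem 1.2 let $E=e+\Sigma(0,\cdot)$. Then $\{E=0\}$ is a strictly convex $C^2$ surface, and there is a real function $Z(\mathbf k)=1+O(\lambda^2)$ with*
$$
\hat G(k)^{-1}=\frac{ik_0}{Z(\mathbf k)}+E(\mathbf k)+O\big(\lambda^2k_0^2\log^2(2+|k_0|^{-1})\big).
$$
*The momentum distribution $n$ of the Gibbs state satisfies, in the thermodynamic limit,*
$$
\sup_{\mathbf k}\Big|n(\mathbf k)-\frac1{1+e^{\beta E(\mathbf k)}}\Big|\le C\lambda^2 .
$$

At $\beta=e^{c/|\lambda|}$ the occupation number thus drops from $1-O(\lambda^2)$ to $O(\lambda^2)$ across a shell of exponentially small width.

There are two main examples.

* *The three-dimensional Hubbard model*, with $e=2\sum_i(1-\cos k_i)-\mu$. Theorem 1.1 applies for $\mu\notin\{0,4,8,12\}$, and Theorem 1.2 for $0<\mu<2$.
* *The continuum Fermi gas*, with $e=|\mathbf k|^2-\mu$, $\mu>0$, a smooth real even $\hat V$, and a real even cut-off $\varphi\in C_c^\infty$ on each field in the interaction. Choose units in which the Fermi ball and $\operatorname{supp}\varphi$ lie in $\{|\mathbf k|<1\}$. The remaining modes decouple and there are no Umklapp terms. So $e$ can be made periodic, and both theorems apply.

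The Coulomb potential is not covered.

### 1.2 Outline of the Paper

A propagator $g$ at distance $\Lambda$ from the Fermi surface has size $\Lambda^{-1}$. Individual Feynman graphs can be estimated with this size, but there are $n!$ of them at order $n$. Determinant bounds remove the factorial, but they use the $L^1$ norm of the kernel of $g$, which is of order $\Lambda^{-2}$ for a sphere in three dimensions.

In Section 2 we set up a multiscale expansion in trees and determinants. Section 3 contains the new step. We represent the determinants by fermionic operators, and bound a branch with $M$ leaves using only the factor $\Lambda^{-1}$ per line, at the price $M^{M/2}$. We pay this price only for $M\lesssim\log\beta$. Larger branches cost a power of $\beta$, but so rarely that the cost per vertex is bounded.

In Section 4 we show that these losses and the sums over scales together amount to one factor $\log\beta$ per loop. Theorem 1.1 is proved in Section 5, and Theorem 1.2 and its corollary in Section 6.

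## 2 Reduction to Tree Amplitudes

In this section we define the expansion and state the bound on its coefficients, Proposition 2.2.

### 2.1 Notation and Conventions

Let $\mathbb X=\mathbb R\times\mathbb Z^d$, with $\int dx$ denoting integration in time and summation in space. Let $\mathcal M\subset\mathbb R\times\mathbb T^d$ be the set of Matsubara frequencies and momenta of the box, and put $\int_{\mathcal M}=(\beta L^d)^{-1}\sum_{k\in\mathcal M}$. A multiplier $g(k)$ has a kernel $\check g$ on $\mathbb X$ and a periodized kernel $g^{\rm per}(x)=\int_{\mathcal M}g(k)e^{ikx}$.

We put $p=d+2$ and $\Lambda_j=4^{-j}$, and let $J$ be the least integer with $4^J\ge2\beta$. Then $J\le C\log\beta$ and $4^J\le8\beta\le L$. Fix a smooth radial $\chi:\mathbb C\to[0,1]$ equal to $1$ on the unit disc and to $0$ outside the disc of radius $2$.

We write $\mathbb E_g$ for the Grassmann Gaussian expectation with $\mathbb E_g\zeta_\sigma(x)\bar\zeta_\tau(y)=\delta_{\sigma\tau}g^{\rm per}(x-y)$. External fields $\psi$ contain an arbitrarily large but finite set of Fourier modes.

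We use the Brydges–Battle–Federbush formula [18]. Consider the truncated expectation in $\zeta$ of $r$ even monomials in $\psi+\zeta$. It is a sum over the choice of the *external* factors, which are left as $\psi$, and of a set $\mathcal T$ of $r-1$ disjoint pairs $(\zeta,\bar\zeta)$ joining the monomials into a tree. Each summand is the product of the external fields and
$$
\pm\prod_{(f,f')\in\mathcal T}\delta_{\sigma_f\sigma_{f'}}g^{\rm per}(x_f-x_{f'})\int dP_{\mathcal T}(u)\,\det\big(\langle u_f,u_{f'}\rangle\,\delta_{\sigma_f\sigma_{f'}}\,g^{\rm per}(x_f-x_{f'})\big).\tag{2.1}
$$
The determinant runs over the remaining factors. The $u_f$ are real unit vectors, and the sign and the probability measure $P_{\mathcal T}$ do not depend on the positions. Expanding the determinants gives back the connected Feynman graphs, each distributed over its spanning trees.

We always *unfold* the tree lines. That is, we fix one point in the box, integrate the others over $\mathbb X$, and replace $g^{\rm per}$ by $\check g$ on $\mathcal T$. This changes nothing, because the part beyond a tree line is odd in the fields, hence antiperiodic in time and periodic in space.

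### 2.2 Extraction of the Ultraviolet Part

Let $D_0=ik_0+e$ and $\Gamma=1/D_0$, with left limits at equal times. Let $\mathcal V$ be minus the time integral of the interaction, written in Grassmann fields. By the Dyson series and Wick's theorem, $\mathcal Z(\psi)=\sum_n\frac{\lambda^n}{n!}\mathbb E_\Gamma\mathcal V(\psi+\zeta)^n$ satisfies $\mathcal Z(0)=\Xi_L/\Xi_L|_{\lambda=0}$. If this is non-zero, then
$$
\mathcal Z(\psi)=\mathcal Z(0)\big(1-(\bar\psi,A\psi)+\dots\big),\qquad\hat G_L=\Gamma-\Gamma^2A.\tag{2.2}
$$
By symmetry, all quadratic forms that occur are Fourier multipliers and scalar in spin.

Put $\chi_0=\chi(D_0)$ and $g_{-1}=(1-\chi_0)/D_0$. For a complex coupling $z$ let $V_0=\log\mathbb E_{g_{-1}}e^{z\mathcal V(\psi+\zeta)}$.

**Lemma 2.1.** *There are real measures $\nu_{n,m}$, invariant under spatial inversion, such that*
$$
V_0=\sum_{n\ge1}z^n\sum_{m\le2n+2,\ m\text{ even}}\ \int_{\rm box}dx\int d\nu_{n,m}(y,a)\prod_{i=1}^m\psi_{a_i}(x+y_i),
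$$
$$
\|\nu_{n,m}\|:=\int(1+\max_i|y_i|)^p\,d|\nu_{n,m}|\le C^n .
$$
*Here $y_i\in\mathbb X$, and $a_i$ specifies the spin and whether the field is barred. For $n=1$ all time components of the $y_i$ vanish.*

**Proof:** Write $g_{-1}=(ik_0+1)^{-1}+h$. All derivatives of $h$ are $O((1+|k_0|)^{-2})$, so $\check g_{-1}$ is bounded and decays rapidly.

The first summand is a thermal propagator. By Pedra and Salmhofer [19], its $\ell\times\ell$ determinants of the form (2.1) are bounded by $C^\ell$, uniformly in $\beta$ and $L$. The same holds for $h$ by Gram's inequality, and then for the sum by Laplace expansion.

Now apply (2.1) to $n$ copies of $\mathcal V$ and unfold. There are at most $C^nn!$ summands, and $1+|y|$ is submultiplicative along the tree. $\square$

### 2.3 The Multiscale Expansion

By (1.1) there is an $\eta>0$ such that $\{|e|\le2\eta\}$ is covered by finitely many boxes, on each of which some $|\partial_re|\ge2\eta$. We call multipliers $g_0,\dots,g_j$, with $j<J$, *regular* if
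$$
|\partial^\alpha g_i|\le C_0\Lambda_i^{-1-|\alpha|}\quad(|\alpha|\le p),\qquad\operatorname{supp}g_i\subset\mathcal S_i=\{|k_0|\le4\Lambda_i,\ |E_i(\mathbf k)|\le4\Lambda_i\}\tag{2.3}
$$
for real functions $E_i$ with $\|E_i-e\|_{C^1}\le\eta$. The constant $C_0$ is fixed in Section 5 in terms of $e$ and $\chi$.

Given such multipliers, define formal power series in $z$ by
$$
V_i=F_i-(\bar\psi,Q_i\psi)+W_i,\qquad V_{i+1}=\log\mathbb E_{g_i}e^{W_i(\psi+\zeta)},\tag{2.4}
$$
where $F_i$ is constant and $W_i$ has degree at least four.

Iterating (2.1) writes $V_{j+1}$ as a sum of *terms* $\mathfrak t$. A term has the following data:

* vertices $\nu_{n_v,m_v}$ with $m_v\ge4$, and an order $n=\sum n_v$;
* one *node* $b$ for each application of (2.1), with a label $i_b\le j$, a factor $1/r_b!$, $r_b-1$ tree lines $g_{i_b}$, and a determinant of size $\ell_b\ge0$;
* $m$ external legs.

The tree lines of all nodes together form a spanning tree. Since $m_v\le2n_v+2$, there are at most $4n$ half-lines, and
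$$
\sum_b\ell_b=\sum_v\Big(\frac{m_v}2-1\Big)+1-\frac m2\le n+1-\frac m2.\tag{2.5}
$$
The *weight* of the term is
$$
\omega(\mathfrak t)=\prod_v\|\nu_{n_v,m_v}\|\prod_b\frac{\Lambda_{i_b}^{\ell_b-r_b+1}}{r_b!}.
$$
After unfolding, a term with $m=2$ is a convolution operator on $\mathbb X$. Summing the symbols of the terms with external spin $1$ defines $Q_{j+1}(k)$ for all $k\in\mathbb R\times\mathbb T^d$. A superscript $(n)$ denotes the coefficient of $z^n$.

**Proposition 2.2.** *There is a constant $K$ such that, for $0\le j\le J$ and regular $g_0,\dots,g_{j-1}$,*
$$
|F_j^{(n)}|\le\beta L^dK^nJ^n,\qquad|\partial^\alpha Q_j^{(n)}|\le K^nJ^{n-1}\Lambda_j^{1-|\alpha|}\quad(|\alpha|\le p).
$$

For $j=0$ this is Lemma 2.1. The other cases are proved in the next two sections.

## 3 A Fermionic Estimate for Trees

The result of this section is the following bound on a single term. We use the convention $0^0=1$.

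**Proposition 3.1.** *Let $g_0,\dots,g_j$ be regular. Let $\mathfrak t$ be a term of $V_{j+1}$ of order $n$, and put*
$$
B(\mathfrak t)=C^n\omega(\mathfrak t)\prod_b\min\{\ell_b,J\}^{\ell_b}.
$$
*If $m=0$, the value of $\mathfrak t$ is bounded by $\beta L^dB(\mathfrak t)$. If $m=2$, the derivative $\partial^\alpha$ of its symbol is bounded by $\Lambda_j^{-|\alpha|}B(\mathfrak t)$ for $|\alpha|\le p$.*

### 3.1 One-Body Estimates

Let $w_R(x)=(1+|x-x_*|/R)^p$, with an arbitrary center $x_*\in\mathbb X$. The following bounds are of Agmon–Hörmander type [20].

**Lemma 3.2.** *Let $1\le R\le4^J$ and $\rho=\max\{R,\Lambda_i^{-1}\}$. For any Hilbert space valued function $\Phi$ on $\mathbb X$,*
$$
\int_{\mathcal S_i}\|\hat\Phi\|^2dk+\int_{\mathcal M}1_{\mathcal S_i}\|\hat\Phi\|^2\le C(\Lambda_iR)^2\|w_R\Phi\|_2^2,\tag{3.1}
$$
$$
\rho\,\|w_\rho(\check g_i*\Phi)\|_2\le C\Lambda_i^{-1}R\,\|w_R\Phi\|_2 .\tag{3.2}
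$$
*Moreover $\int_{\mathcal M}|g_i|\le C\Lambda_i$ and $\|(1+\Lambda_i|x|)^p\check g_i\|_2\le C$.*

**Proof:** By the choice of $\eta$, the set $\mathcal S_i$ is a union of boundedly many pieces with the following property: for some $r$, every section parallel to the $(k_0,k_r)$-plane has area at most $C\Lambda_i^2$. This is trivial if $4\Lambda_i>\eta$. It also holds for the discrete measure, since $\Lambda_i\ge1/(8\beta)\ge1/L$. The last two claims follow from this, (2.3) and Plancherel's theorem.

If $\Phi$ is supported in a half-open cube of side $R$, apply Cauchy–Schwarz in $(x_0,x_r)$ and Plancherel in the other variables. For the discrete measure this uses $R\le L$. This proves (3.1) for such $\Phi$, and summing over cubes gives the general case.

For (3.2), Plancherel and the Leibniz rule give
$$
\|w_\rho(\check g_i*\Phi)\|_2\le C\Lambda_i^{-1}\sum_{|\alpha|\le p}\rho^{-|\alpha|}\|1_{\mathcal S_i}\partial^\alpha\hat\Phi\|_2 ,
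$$
where we took $x_*=0$. Each summand with $\alpha\ne0$ is at most $C(R/\rho)\|w_R\Phi\|_2$. So is the summand $\alpha=0$, by (3.1) and $\min\{1,\Lambda_iR\}=R/\rho$. $\square$

### 3.2 Operator Representation of the Determinants

Fix the variables $(y,a)$ of all vertices and the vectors $u$ of all nodes. Our bounds will be uniform in them. A half-line that belongs to a determinant is called a *leaf*.

For a leaf $f$ of a node with propagator $g$ put
$$
\varphi_{f,x}=|g|^{1/2}e^{-ikx}\otimes u_f\otimes e_{\sigma_f},\qquad\varphi'_{f,x}=g|g|^{-1/2}e^{-ikx}\otimes u_f\otimes e_{\sigma_f}.
$$
The first factors lie in the finite-dimensional space $L^2(\mathcal M\cap\{g\ne0\})$, and different nodes are given orthogonal spaces. Following [21], take two anticommuting families $a_1,a_2$ of CAR operators. Represent a leaf of type $\zeta$ or $\bar\zeta$, respectively, by
$$
X_f(x)=a_1(\varphi_{f,x})+a_2^*(\overline{\varphi_{f,x}}),\qquad X_f(x)=a_1^*(\varphi'_{f,x})-a_2(\overline{\varphi'_{f,x}}).
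$$
All these operators anticommute. By Wick's theorem, the product of the determinants of $\mathfrak t$ equals $\pm\langle\Omega,\prod_fX_f(x_f)\Omega\rangle$. The factors may be written in any order, and the sign is independent of the positions. Furthermore
$$
\{X_f(x),X_f(y)^*\}=2\int_{\mathcal M}|g|\,e^{\pm ik(x-y)}.\tag{3.3}
$$

A *branch* is either a leaf $X_f$, or a function
$$
X(x)=\int\check g_i(\pm(x-x'))\,X_1(x'+y_1)\cdots X_r(x'+y_r)\,dx',\qquad r\ge3\text{ odd},\tag{3.4}
$$
where $X_1,\dots,X_r$ are branches with disjoint sets of leaves. Since all vertices have even degree, the part of $\mathfrak t$ beyond a tree line is a branch whenever it has no external leg.

Let $\omega(X)$ be the product of $\Lambda_i^{-1}$ over the lines of $X$ and of $\Lambda_i^{1/2}$ over its leaves. Let $M$ be the number of its leaves, $M_b$ of which belong to the node $b$. There are fewer than $M$ lines.

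### 3.3 Estimation of Branches

We first consider independent leaves. Let $X^\otimes$ be obtained from $X$ by replacing all products in (3.4) by tensor products, so that each leaf acts on its own copy of the Fock space of its node.

**Lemma 3.3.** *It holds that $\sup_x\|X^\otimes(x)\|\le C^M\omega(X)$.*

**Proof:** For a function $U$ on $\mathbb X$ whose values are operators between two Hilbert spaces, let $[U]$ be the least number such that
$$
\sup_x\|U(x)\|\le[U],\qquad\Big\|\int U(x)\Phi(x)\,dx\Big\|\le[U]\,R\,\|w_R\Phi\|_2
$$
for all $\Phi$, all centers and all $1\le R\le4^J$. This quantity is translation invariant. The second condition bounds an operator between Hilbert spaces, so it survives tensoring with an identity. Writing $U\otimes Y=(U\otimes1)(1\otimes Y)$ we obtain
$$
[U\otimes Y]\le[U]\sup_x\|Y(x)\|.\tag{3.5}
$$
Lemma 3.2 gives, for either orientation of the kernel,
$$
[\check g_i*U]\le C\Lambda_i^{-1}[U].\tag{3.6}
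$$
Indeed, the second condition follows from (3.2). The first follows by testing $U$ with $\check g_i(x-\cdot)$ times a fixed vector, at $R=\Lambda_i^{-1}$.

We construct inductively a function $U$ and a constant self-adjoint unitary $\Theta$ such that
$$
\{X^\otimes(x),X^\otimes(y)^*\}=U(y)^*\Theta U(x),\qquad[U]\le C^M\omega(X).\tag{3.7}
$$
This suffices: as in [12, Section 5.1], $\|X\|^2\le\|\{X,X^*\}\|$, so the identity in (3.7) implies $\|X^\otimes(x)\|\le[U]$.

For a leaf take $\Theta=1$ and $U(x)\phi=\phi\otimes\sqrt{2|g_i|}e^{\pm ikx}$. The identity is (3.3), and $[U]\le C\Lambda_i^{1/2}$ by (3.1).

Suppose (3.7) holds for $X_1,\dots,X_r$, translated as in (3.4). With the column $Y_l=(X_l^\otimes,U_l)$ it reads
$$
X_l^\otimes(x)X_l^\otimes(y)^*=Y_l(y)^*\big((-1)\oplus\Theta_l\big)Y_l(x),
$$
and $\|Y_l(x)\|\le\sqrt2\,[U_l]$. Take the tensor product of these identities and put $P=\bigotimes_lX_l^\otimes$.

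The component $P$ of $\bigotimes_lY_l$ contributes $(-1)^rP(y)^*P(x)$. Since $r$ is odd, moving this to the left produces the anticommutator. Hence $\{P(x),P(y)^*\}=U'(y)^*\Theta U'(x)$, where $\Theta$ is a self-adjoint unitary and
$$
U'=\bigoplus_{l=1}^rX_1^\otimes\otimes\dots\otimes X_{l-1}^\otimes\otimes U_l\otimes Y_{l+1}\otimes\dots\otimes Y_r .
$$
Every summand contains a factor $U_l$, so (3.5) gives $[U']\le r2^{r/2}\prod_l[U_l]$. Finally convolve $P$ and $U'$ with the kernel in (3.4) and use (3.6). The numbers $r$ add up to at most $2M$ over the branch, so the accumulated constant is at most $C^M$. $\square$

We return to the actual leaves by decoupling, a device familiar from the theory of Gaussian chaos.

**Lemma 3.4.** *It holds that $\sup_x\|X(x)\|\le C^M\omega(X)\prod_bM_b^{M_b/2}$.*

**Proof:** The leaves of a node $b$ are linear combinations of finitely many self-adjoint Clifford generators $\gamma_{b,\mu}$. Give each leaf $f$ its own family $\gamma^f_{b,\mu}$, with all families anticommuting. Call the resulting branch $\tilde X$.

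Every monomial of $\tilde X$ contains exactly one generator from each family, in a fixed order. In the Jordan–Wigner representation $\tilde X$ is therefore $X^\otimes$ times a fixed unitary.

The elements $\gamma'_{b,\mu}=M_b^{-1/2}\sum_{f\in b}\gamma^f_{b,\mu}$ obey the same relations as the $\gamma_{b,\mu}$, and we identify the two. Let $\mathcal E$ be the trace-preserving conditional expectation onto the algebra they generate. It is a contraction.

Complete the $\gamma'$ to an orthonormal system of generators. Then $\mathcal E$ annihilates every basis monomial containing a new generator. It therefore acts on an antisymmetrized product by projecting each factor, $\gamma^f_{b,\mu}\mapsto M_b^{-1/2}\gamma_{b,\mu}$.

The leaves anticommute both before and after this projection, so their products are antisymmetrized products. Hence $\mathcal E\tilde X=\prod_bM_b^{-M_b/2}X$, and Lemma 3.3 gives the claim. $\square$

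**Lemma 3.5.** *It holds that $\sup_x\|X(x)\|\le C^M\omega(X)\prod_b\min\{M_b,J\}^{M_b/2}$.*

**Proof:** Call a sub-branch, and its top line, *heavy* if it has more than $J$ leaves, and *light* otherwise. We apply Lemma 3.4 to each maximal light sub-branch. Together these produce at most the stated product over $b$.

The heavy lines form a rooted tree. Its lowest lines carry disjoint sets of more than $J$ leaves, so there are at most $M/J$ of them. The heavy tree thus splits into at most $2M/J$ unbranched paths.

Along such a path we move the heavy factor to the right in each product. Up to signs, reflections and translations, the branch at the top of the path is then
$$
X'=\check g_{i_1}*\big(Y_1\,\check g_{i_2}*(Y_2\cdots\check g_{i_q}*Y_q)\big).
$$
Here $Y_1,\dots,Y_{q-1}$ are products of light branches, and $Y_q$ is the product of all branches at the bottom vertex.

Put $R=4^J$. By (3.2) and duality, convolution with $\check g_i$ has norm at most $C\Lambda_i^{-1}$ with respect to $\|w_R^{-1}\,\cdot\,\|_2$. Translations only move the center of the weight. Apply $X'(x)$ to a fixed vector, and use Cauchy–Schwarz with the last bound of Lemma 3.2 on the top line. This gives
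$$
\|X'(x)\|\le C^q\,\|w_R^{-1}\|_2\prod_{l=1}^q\Lambda_{i_l}^{-1}\sup_y\|Y_l(y)\|,\qquad\|w_R^{-1}\|_2\le C2^{(d+1)J}.
$$
Use this for all paths, from the bottom up. The factors $2^{(d+1)J}$ multiply to at most $4^{(d+1)M}$. $\square$

**Proof of Proposition 3.1:** Let $m=0$ and root the tree at a vertex. We then have the vacuum expectation of a product of branches, integrated over the box. Apply Lemma 3.5 and integrate over the variables fixed in Section 3.2. Since the node $b$ has $2\ell_b$ leaves, this gives the claim.

For $m=2$, consider the path in the tree between the two external legs. For fixed values of those variables, the term is the vacuum matrix element of an operator
$$
Y_0\,g_{i_1}Y_1\cdots g_{i_q}Y_q
$$
on the Fock space valued $L^2(\mathbb X)$. The $g_{i_l}$ act as Fourier multipliers, and each $Y_l$ is a translation followed by multiplication with a product of branches.

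The matrix element is a convolution operator, so the supremum of its symbol equals its norm. This is at most $\prod\|g_{i_l}\|_\infty\prod\|Y_l\|$, and Lemma 3.5 gives the case $\alpha=0$.

A derivative of the symbol is a commutator with $x$. It either differentiates one $g_{i_l}$ or produces the displacement of one translation. This yields at most $(2n)^{|\alpha|}$ operators of the same form, each controlled by (2.3) and the moments in $\|\nu\|$. Only the supremum of $\partial^\alpha g_i$ is used, so no derivatives are lost. $\square$

## 4 Summation over Scales

We now sum the weights.

**Proposition 4.1.** *Let $m\in\{0,2\}$ and $N\ge j+1$. Summing over the terms of $V_{j+1}$ of order $n$ with $m$ legs,*
$$
\sum_{\mathfrak t}\omega(\mathfrak t)\prod_b\min\{\ell_b,N\}^{\ell_b}\le C^nN^{n-m/2}\Lambda_j^{2-m/2}.
$$

**Proof:** Let $h(\mathfrak t)$ be the number of nodes with $\ell_b\ge1$. For $\ell\ge1$ we have $\min\{\ell,N\}^\ell\le2^\ell N^{\ell-1}$. By (2.5) it therefore suffices to show
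$$
\sum_{\mathfrak t}\omega(\mathfrak t)N^{-h(\mathfrak t)}\le C^nN^{-1}\Lambda_j^{2-m/2}.\tag{4.1}
$$

Fix a small $z>0$. Let $a_i(m)$ be the sum of $\Lambda_i^{m/2-2}z^n\omega N^{-h}$ over all terms of $W_i$ with $m$ legs. Let $\tilde a_i(m)$ be the same sum over the terms of $V_{i+1}$. Then $a_{i+1}(m)=16\cdot2^{-m}\tilde a_i(m)$ for $m\ge4$.

At a node that joins $r$ terms with $m_1,\dots,m_r$ legs we have
$$
m=\sum_lm_l-2(r-1)-2\ell,\tag{4.2}
$$
so the powers of $\Lambda_i$ cancel exactly.

Consider $\sum_m\tilde a_i(m)6^m$. A half-line not on a tree line is either external or a leaf, which gives a factor $6+1$. So the nodes with $r=1$ contribute at most $\sum_ma_i(m)7^m$.

For $r\ge2$ there are $(r-2)!/\prod_l(q_l-1)!$ trees with degrees $q_l$. Since $\sum_qq\binom mq7^{m-q}\le9^m$, these nodes contribute at most $(\sum_ma_i(m)9^m)^r$.

By (4.2), a node with $m\le4$ has $\ell\ge1$, and so carries a factor $N^{-1}$, unless it is the trivial node with $r=1$ and $m_1=4$. Put
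$$
f_i=12^4a_i(4),\qquad u_i=\sum_{m\ge6}12^ma_i(m),\qquad\phi_i=f_i+u_i.
$$
Note that $16(7/12)^6\le2/3$. As long as $\phi_i\le1/2$ we obtain
$$
f_{i+1}\le f_i+\frac{32}N\phi_i,\qquad u_{i+1}\le\frac23u_i+32\phi_i^2,\qquad\tilde a_i(0)+\tilde a_i(2)\le\frac2N\phi_i .
$$
By Lemma 2.1 we can fix $z$, independently of $N$, so that $f_0,u_0\le\delta:=e^{-64}/384$. Induction gives $f_i,u_i\le\delta(1+64/N)^i\le1/384$ for $i\le N$. Hence $\tilde a_j(0)+\tilde a_j(2)\le1/N$, which implies (4.1). $\square$

Propositions 3.1 and 4.1, with $N=J$, prove Proposition 2.2.

## 5 Controlling the Fermi Surface

In this section we choose the propagators and conclude Theorem 1.1. As in [7], the quadratic term is absorbed into the covariance at each step, and the cut-offs follow the moving Fermi surface.

Let $z_*=\kappa/J$ and $\lambda_*=4^{-5}z_*$, with $\kappa$ small. We write $o(1)$ for quantities that tend to zero with $\kappa$, uniformly in all other parameters. For regular propagators, Proposition 2.2 gives
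$$
|\partial^\alpha Q_j(z)|\le2K|z|\Lambda_j^{1-|\alpha|},\qquad|z|\le z_*.\tag{5.1}
$$

The identities (2.4) then hold for $|z|\le z_*$, and not only formally. Indeed, suppose $W_j$ is analytic there. Then so is $\mathbb E_{g_j}e^{W_j}$, since the Grassmann algebra is finite-dimensional. Its constant term is $e^{F_{j+1}}\ne0$, so its logarithm is analytic too.

### 5.1 Choice of the Propagators

Fix $\lambda_0\in[-\lambda_*,\lambda_*]$ and let $\mathbb D_j=\{|\lambda-\lambda_0|<\lambda_*\Lambda_j\}$. A superscript $\circ$ denotes evaluation at $\lambda=\lambda_0$. With $Q_j$ taken at $z=\lambda$, define
$$
D_{j+1}=D_j+Q_j,\qquad\chi_j=\chi(D_j^\circ/\Lambda_j),\qquad g_j=\frac{\chi_j-\chi_{j+1}}{D_j+\chi_jQ_j}.
$$
This is a recursion, since $Q_j$ depends only on $g_0,\dots,g_{j-1}$.

**Lemma 5.1.** *For small $\kappa$ and $j<J$, the propagator $g_j$ is analytic in $\lambda\in\mathbb D_j$ and satisfies (2.3) with $E_j=D_j^\circ(0,\cdot)$. Moreover $\chi_j=1$ near $\operatorname{supp}\chi_{j+1}$, and $\chi_J=0$ on $\mathcal M$.*

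**Proof:** Assume the claims about $g_i$ for $i<j$. Then $Q_0,\dots,Q_j$ satisfy (5.1), and $Q_i$ is analytic on $\mathbb D_i$. For $i\le j+1$ and $\lambda\in\mathbb D_j$ we get
$$
\|D_i-D_0\|_{C^1}=o(1),\qquad|\partial^\alpha D_i|\le C\Lambda_j^{1-|\alpha|}\quad(1\le|\alpha|\le p).
$$
Here $C$ is independent of $K$ once $K\kappa$ is small. The Schwarz lemma, applied to each $Q_l$ on $\mathbb D_l$, gives
$$
|D_i-D_i^\circ|\le8K\lambda_*J\Lambda_j=o(1)\Lambda_j.\tag{5.2}
$$

At $\lambda_0$ all kernels are real and invariant under spatial inversion, inductively and term by term. So $D_i^\circ$ is even in $\mathbf k$ and $\overline{D_i^\circ(k)}=D_i^\circ(-k)$. In particular $E_i$ is real. Since $D_i^\circ=ik_0+E_i+o(1)|k_0|$,
$$
|D_i^\circ(k)|\ge\tfrac12|ik_0+E_i(\mathbf k)|.\tag{5.3}
$$
This gives the support condition. It also gives $\chi_J=0$ on $\mathcal M$, because $4\Lambda_J<\pi/\beta$.

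On $\operatorname{supp}\chi_{j+1}$ we have $|D_j^\circ|\le(\frac12+o(1))\Lambda_j$, so $\chi_j=1$ nearby. On $\operatorname{supp}(\chi_j-\chi_{j+1})$ we therefore have $|D_{j+1}^\circ|\ge\Lambda_j/4$. By (5.1) and (5.2), the denominator of $g_j$ is at least $\Lambda_j/8$ in modulus there. The chain rule now gives (2.3), with $C_0$ depending only on $e$ and $\chi$. $\square$

### 5.2 Conclusion of Theorem 1.1

Let $\lambda\in\mathbb D_J$ and $\Gamma_j=\chi_j/D_j$. By the preceding proof, $D_j$ and $D_j+\chi_jQ_j$ have modulus at least $c/\beta$ on $\mathcal M$. On $\mathcal M$ we have
$$
\tilde\Gamma_j:=\frac{\Gamma_j}{1+\Gamma_jQ_j}=g_j+\Gamma_{j+1},\qquad\Gamma_J=0 .
$$
Put $\mathcal Z_j(\psi)=\mathbb E_{\Gamma_j}e^{V_j(\psi+\zeta)}$, so that $\mathcal Z_0=\mathcal Z$ and $\mathcal Z_J=e^{V_J}$. With $\theta_j=(1+\Gamma_jQ_j)^{-1}$, completing the square gives
$$
\mathcal Z_j(\psi)=e^{F_j}\Big(\prod_{k\in\mathcal M}\theta_j^{-s}\Big)e^{-(\bar\psi,\theta_jQ_j\psi)}\,\mathcal Z_{j+1}(\theta_j\psi).
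$$
Hence $\Xi_L\ne0$. The quadratic kernels, defined as in (2.2), satisfy
$$
A_j=\theta_jQ_j+\theta_j^2A_{j+1},\qquad A_J=Q_J.\tag{5.4}
$$
In particular $\hat G_L$ is bounded uniformly in $L$.

The discs $\mathbb D_J$, for $|\lambda_0|\le\lambda_*$, fill a convex domain independent of $L$. On it the functions $G_L(k_0,\mathbf x)$ are uniformly bounded. The functions $(\beta L^d)^{-1}\log\Xi_L$ are bounded at $0$ and have real parts bounded above. Both families are therefore normal.

Their Taylor coefficients at $\lambda=0$ are finite sums of connected Feynman integrals. These converge as $L\to\infty$, since the free propagator decays rapidly in space at fixed $\beta$. Vitali's theorem proves the first part of Theorem 1.1.

For the second part take $\lambda=\lambda_0$. Keeping the $g_j$ fixed, define for $|z|\le z_*$
$$
T_J=0,\qquad\Sigma_j=Q_j+T_j,\qquad T_j=\frac{\Sigma_{j+1}}{1-g_j\Sigma_{j+1}},\qquad\Sigma=\frac{\Sigma_0}{1-g_{-1}\Sigma_0}.\tag{5.5}
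$$
Downward induction gives $|\Sigma_j|\le4K|z|\Lambda_j$, and all denominators are $1+o(1)$.

Each $k$ lies in the support of at most two of the $g_j$, and near $k$ we have $T_j=\Sigma_{j+1}$ for all other $j$. Together with (5.1) this yields
$$
|\Sigma|\le C|z|,\qquad|\nabla\Sigma|\le C|z|J,\qquad\|\Sigma\|_{C^3}+\|T_0\|_{C^3}\le C|z|4^{3J}.\tag{5.6}
$$

At $z=\lambda$ we claim that $A_j(1+\Gamma_j\Sigma_j)=\Sigma_j$ on $\mathcal M$. This holds for $j=J$. If it holds for $j+1$, division by $1-g_j\Sigma_{j+1}$ gives $A_{j+1}(1+\tilde\Gamma_jT_j)=T_j$. The claim for $j$ then follows from (5.4) and the identity $\theta_j(1+\Gamma_j\Sigma_j)=1+\tilde\Gamma_jT_j$.

One more division gives $A(1+\Gamma\Sigma)=\Sigma$. By (2.2) this means $\hat G_L=(D_0+\Sigma)^{-1}$. By (5.6) the functions $\Sigma$ converge locally in $C^2$ along a subsequence $L\to\infty$, and the limit has the stated properties. $\square$

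## 6 Analysis of the Self-Energy

We now assume the hypotheses of Theorem 1.2 and keep $\lambda=\lambda_0$ real. By (5.6) and Cauchy's estimate in $z$, the high orders are negligible:
$$
\Big\|\sum_{n>J}\lambda^nT_0^{(n)}\Big\|_{C^3}\le C\lambda^2z_*^{-1}4^{3J}4^{-5(J-1)}\le C_\kappa\lambda^2.\tag{6.1}
$$
At orders $n\le J$ we can afford to expand the determinants and estimate graph by graph.

### 6.1 Cancellation of Reducible Graphs

Expanding the determinants gives connected graphs whose lines carry labels. A *cluster at level $i$* is a connected component of the graph formed by all vertices and the lines with label at most $i$. Its *legs* are its remaining half-lines.

Call a two-legged graph *admissible* if its only two-legged cluster is the whole graph. By (2.4), $Q_{j+1}$ is the sum of the admissible graphs with largest label $j$.

A *bridge* is a line whose removal disconnects the graph. By parity a bridge separates the two external legs, so it carries the external momentum. Let $P_j^{(n)}$ be the part of $Q_{j+1}^{(n)}$ that comes from graphs without bridges.

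**Lemma 6.1.** *On $\mathcal M$ it holds that $T_0^{(n)}=\sum_{j<J}P_j^{(n)}$.*

**Proof:** Let $\mathcal G_j$ be the class of admissible graphs with largest label at least $j$ and no bridge of label at least $j$. Let $T_j'$ be their sum, as a formal series in $z$. Then $Q_{j+1}+T'_{j+1}$ is the sum of the admissible graphs with largest label at least $j$ and no bridge of label greater than $j$. We claim that these are exactly the chains of graphs from $\mathcal G_j$ joined by bridges of label $j$.

Take such a graph and cut its bridges of label $j$. Each piece contains a label at least $j$, since otherwise it would be a proper two-legged cluster.

Suppose a piece had a proper two-legged cluster at level $i$. This cannot be a cluster of the whole graph. So $i\ge j$ and one of its legs is a cut bridge. Its other leg is then a bridge of label greater than $i$, which is excluded. Thus every piece lies in $\mathcal G_j$.

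Conversely, take a chain. Its clusters at levels below $j$ are proper clusters of the pieces. A cluster at level $i\ge j$ meets consecutive pieces in clusters with $m_a\ge2$ legs, and has $2+\sum_a(m_a-2)$ legs itself. If this number is two, the cluster consists of whole pieces. It then contains the adjacent bridges, and so is the whole chain. This proves the claim.

Summing the chains as in Dyson's equation gives $Q_{j+1}+T'_{j+1}=T_j'/(1+g_jT_j')$. Since $T'_J=0$, comparison with (5.5) shows that $T_j'=T_j$. The class $\mathcal G_0$ consists of the admissible graphs without bridges. $\square$

### 6.2 Estimation of Irreducible Graphs

The next bound uses the gain from overlapping loops found in [4].

**Proposition 6.2.** *For small $\kappa$, $n\le J$ and $j<J$,*
$$
|\partial^\alpha P_j^{(n)}|\le C^n(n+j)^{n-1}\cdot\begin{cases}\Lambda_j,&|\alpha|\le1,\\1,&|\alpha|=2.\end{cases}\tag{6.2}
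$$
*Moreover $P_j^{(1)}$ is independent of $k_0$, and $\|P_j^{(1)}\|_{C^2}\le C\Lambda_j$.*

**Proof:** A term $\mathfrak t$ gives at most $\prod_b\ell_b!$ graphs. In each of them, assign independent momenta in $\mathcal M$ to the loop lines, that is, the lines that come from determinants. The momentum of a tree line is then a signed sum of the momenta of the loop lines whose cycles pass through it. For lines on the path between the external legs, $\pm k$ is added.

Bound the tree lines by $C\Lambda_i^{-1}$ and use $\int_{\mathcal M}|g_i|\le C\Lambda_i$ for the loop lines. Each graph is then at most $C^n\omega(\mathfrak t)$. Proposition 4.1 with $N=n+j\ge\ell_b$ gives
$$
|\partial^\alpha P_j^{(n)}|\le C^n(n+j)^{n-1}\Lambda_j^{1-|\alpha|},\qquad|\alpha|\le p.\tag{6.3}
$$
For $n=1$ there is a single instantaneous vertex, which gives the last claim of the proposition. We improve (6.3) for $|\alpha|=1,2$ by induction on $j$.

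*Step 1: a convex reference surface.* Put
$$
\tilde D_j=D_0+Q_0+\sum_{i\le j-2}\ \sum_{n\le J}\lambda^nP_i^{(n)},\qquad\tilde E_j=\tilde D_j(0,\cdot).
$$
The function $\tilde E_j$ is real and even. By the induction hypothesis,
$$
\|\tilde D_j-D_0\|_{C^2}\le C(|\lambda|+\lambda^2J^2)=o(1).
$$

A graph of $Q_{i+1}$ with a bridge contains a factor $g_l(k)$ with $l\le i$. It therefore vanishes on $\operatorname{supp}\chi_j$ when $i\le j-2$. By Proposition 2.2, the orders $n>J$ contribute $o(1)\Lambda_J$ to $D_j$. Hence $|\tilde D_j|\le3\Lambda_j$ on $\operatorname{supp}g_j$.

Also $|k_0|\le4\Lambda_j$ there, and $|\tilde E_j-\tilde E_i|=o(1)\Lambda_i$ for $i\le j$ by (6.3). Consequently
$$
\operatorname{supp}g_i\subset\{|k_0|\le4\Lambda_i,\ |\tilde E_j|\le12\Lambda_i\},\qquad i\le j.\tag{6.4}
$$

*Step 2: the gain.* If the path between the external legs has no line, the derivatives fall on a vertex and cost only a constant.

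Otherwise choose a line on the path with the largest label, say $i$. The derivatives cost at most $(Cn)^2\Lambda_i^{-|\alpha|}$ and do not enlarge supports. Removing this line splits the tree into two parts, each with one external leg. By parity an odd number of lines join the two parts. There is no bridge, so at least two loop lines do.

The labels $i_1,i_2$ of these loop lines are at least $i$. Indeed, the cycle of a loop line uses only tree lines of its own node or of earlier nodes contained in it.

Sum first over the two momenta $q_1,q_2$, keeping the support condition of the chosen tree line. By (6.4) and Lemma A.1,
$$
\int_{\mathcal M}\int_{\mathcal M}|g_{i_1}(q_1)|\,|g_{i_2}(q_2)|\,1\big(|\tilde E_j(\mathbf k'\pm\mathbf q_1\pm\mathbf q_2)|\le12\Lambda_i\big)\le C\Lambda_{i_1}\Lambda_{i_2}\Lambda_i,
$$
uniformly in $\mathbf k'$. We have gained a factor $\Lambda_i$.

In both cases the differentiated graph is at most $C^n\omega(\mathfrak t)\Lambda_j^{1-|\alpha|}$, since $\Lambda_i^{1-|\alpha|}\le\Lambda_j^{1-|\alpha|}$. Proposition 4.1 now gives (6.2). $\square$

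### 6.3 Conclusion of Theorem 1.2

We now fix $\kappa$. By Lemma 6.1, the function
$$
\tilde\Sigma_0=Q_0+\sum_{j<J}\sum_{n\le J}\lambda^nP_j^{(n)}+\sum_{n>J}\lambda^nT_0^{(n)}
$$
agrees with $\Sigma_0$ on $\mathcal M$. We may therefore use $\Sigma=\tilde\Sigma_0/(1-g_{-1}\tilde\Sigma_0)$ as the self-energy.

Put $\Sigma_{\rm I}=Q_0^{(1)}+\sum_jP_j^{(1)}$. This is independent of $k_0$ and bounded in $C^2$.

By (6.2), the sum $\sum_{2\le n\le J}\lambda^nP_j^{(n)}$ has $C^1$ norm at most $C\lambda^2(j+1)\Lambda_j$ and $C^2$ norm at most $C\lambda^2(j+1)$. For $\delta=|k-k'|$,
$$
\sum_{j<J}(j+1)\min\{\Lambda_j,\delta\}\le C\delta\log^2\min\{\beta,2+\delta^{-1}\}.
$$
With (6.1) and Lemma 2.1, this shows that $\lambda^{-2}(\tilde\Sigma_0-\lambda\Sigma_{\rm I})$ satisfies the bounds claimed for $\Sigma_{\rm II}$.

So does $\lambda^{-2}(\Sigma-\tilde\Sigma_0)$. Indeed, $\Sigma-\tilde\Sigma_0=g_{-1}\tilde\Sigma_0^2/(1-g_{-1}\tilde\Sigma_0)$, and $g_{-1}$ has bounded derivatives.

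By (6.3) all these functions are bounded in $C^3$ uniformly in $L$. We can thus pass to the limit along a subsequence. $\square$

**Proof of Corollary 1.3:** The norm $\|E-e\|_{C^2}$ is small if $c$ is, so $\{E=0\}$ is strictly convex. The symmetry of $\Sigma$ makes $Z^{-1}=1-i\partial_0\Sigma(0,\cdot)$ real. The formula for $\hat G^{-1}$ is Taylor's theorem in $k_0$.

It follows that $\hat G^{-1}=E+a+ik_0(1+b)$, with real $a,b$ satisfying $|a|\le C\lambda^2\min\{1,|k_0|^{3/2}\}$ and $|b|\le C\lambda^2$. Hence
$$
\Big|\operatorname{Re}\hat G-\frac E{E^2+k_0^2}\Big|\le C\frac{|a|}{k_0^2}+C\lambda^2\frac{|E|}{E^2+k_0^2}.
$$
The right side, summed over $k_0$ with weight $\beta^{-1}$, is at most $C\lambda^2$.

Finally, $n=\frac12-\beta^{-1}\sum_{k_0}\operatorname{Re}\hat G$ holds in finite volume and passes to the limit by dominated convergence. The same expression with $E/(E^2+k_0^2)$ in place of $\operatorname{Re}\hat G$ equals $(1+e^{\beta E})^{-1}$. $\square$

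## A A Volume Estimate

The following is a version of the two-loop volume bound of [4] that is stable under $C^2$ perturbations.

**Lemma A.1.** *Under the hypotheses of Theorem 1.2, let $E$ be real and even, with $\|E-e\|_{C^2}$ small enough. For all $\mathbf k$ and $0<\epsilon_1,\epsilon_2\le\epsilon$, the set*
$$
\{(\mathbf q_1,\mathbf q_2):\ |E(\mathbf q_1)|\le\epsilon_1,\ |E(\mathbf q_2)|\le\epsilon_2,\ |E(\mathbf k\pm\mathbf q_1\pm\mathbf q_2)|\le\epsilon\}
$$
*has measure at most $C\epsilon_1\epsilon_2\epsilon$. If $\epsilon_1,\epsilon_2\ge1/L$, the same holds for the normalized counting measure on lattice momenta.*

**Proof:** The discrete claim follows from the continuous one by replacing lattice points with their cells, since $E$ is Lipschitz. As $E$ is even we may take both signs positive. We may also assume that $\epsilon$ is small.

The surface $S'=\{E=0\}$ is a symmetric radial graph that is $C^2$-close to $S$. Its Gauss map is therefore odd and uniformly bi-Lipschitz. Project $\mathbf q_1,\mathbf q_2$ radially onto $S'$ and enlarge $\epsilon$ by a constant factor. It then suffices to show that $\{|F|\le\epsilon\}\subset S'\times S'$ has measure at most $C\epsilon$, where $F=E(\mathbf k+\mathbf q_1+\mathbf q_2)$.

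Let $\phi\ge\sqrt\epsilon$, and consider a point with $|F|\le\epsilon$ and $|\nabla F|\le\phi$. Then $\mathbf k+\mathbf q_1+\mathbf q_2$ is within $C\epsilon$ of some $\mathbf q_3\in S'$. The normals at $\mathbf q_1$ and $\mathbf q_2$ are parallel to the normal at $\mathbf q_3$ up to $O(\phi)$. Hence $\mathbf q_1,\mathbf q_2=\pm\mathbf q_3+O(\phi)$, and
$$
\mathbf k=(1\pm1\pm1)\mathbf q_3+O(\phi)\pmod{2\pi\mathbb Z^d}.
$$
The coefficient is odd, so it is not zero. All such points are therefore covered by boundedly many balls of radius $c\phi$, for any fixed small $c$.

If such a ball meets $\{|\nabla F|\ge\phi/2\}$, then some directional derivative of $F$ is at least a constant times $\phi$ throughout it, because $\|F\|_{C^2}\le C$. The ball then meets $\{|F|\le\epsilon\}$ in measure at most $C\epsilon\phi^{2d-4}$.

For $d\ge3$ the sum of these bounds over dyadic $\phi\le C$ is at most $C\epsilon$. The remaining set, where $|\nabla F|\le\sqrt\epsilon$, has measure at most $C\epsilon^{d-1}$. $\square$
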